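\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}

\begin{document}

\title[The non-elliptic Schr\"odinger maximal operator on the torus]{Sharp thresholds for the non-elliptic Schr\"odinger maximal operator on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P=X_1^2+\cdots+X_{n-m}^2-X_{n-m+1}^2-\cdots-X_n^2$, where $n\geq 2$ and $0\leq m\leq n/2$. Carleson's problem on the torus asks how large $s$ must be for the Schr\"odinger evolution with symbol $P$ to converge almost everywhere to every datum in $H^s(\T^n)$. In the elliptic case $m=0$ the threshold was recently shown to be $n/(n+2)$. We resolve the problem, up to the endpoint, for all the remaining signatures: the threshold is $(n-1)/n$ if $m=1$, and it is $1$ if $m\geq 2$. The counterexamples use sets of frequencies on which $P$ is affine modulo a large integer. The positive result for $m=1$ rests on a refinement of the periodic Strichartz estimate.
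\end{abstract}

\maketitle

\section{Introduction}

For $P\in\Z[X_1,\dots,X_n]$ and a trigonometric polynomial $f$ on $\T^n=\R^n/\Z^n$, put
\[
T_t^Pf(x)=\sum_{k\in\Z^n}\hat f(k)\,e(k\cdot x+P(k)t),\qquad e(\alpha)=e^{2\pi i\alpha}.
\]
This is the solution of $i\partial_tu+2\pi P(\nabla/2\pi i)u=0$ with $u(\cdot,0)=f$. For general $f$ we take the limit of the partial sums over $|k|_\infty\leq 2^j$. The periodic form of Carleson's problem \cite{Car80} is to find those $s$ for which
\begin{equation}\label{eq:conv}
\lim_{t\to0}T_t^Pf(x)=f(x)\quad\text{for a.e. }x,\text{ whenever }f\in H^s(\T^n).
\end{equation}
We study it for the quadratic forms
\begin{equation}\label{eq:P}
P=X_1^2+\cdots+X_{n-m}^2-X_{n-m+1}^2-\cdots-X_n^2,\qquad n\geq2,\quad 0\leq m\leq n/2.
\end{equation}

On $\R^n$ the threshold is known for each of these forms. For $m=0$ it is $n/(2(n+1))$, by Bourgain \cite{Bou16}, Du, Guth, and Li \cite{DGL17}, and Du and Zhang \cite{DZ19}. For every $m\geq1$ it is $1/2$, by Rogers, Vargas, and Vega \cite{RVV06}. Chu \cite{Chu26} extended the counterexample of \cite{RVV06} to symbols of higher degree that are affine, or nearly affine, along a line.

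On $\T^n$ with $m=0$, Compaan, Luc\`a, and Staffilani \cite{CLS21} deduced \eqref{eq:conv} for $s>n/(n+2)$ from the Strichartz estimates of Bourgain and Demeter \cite{BD15}, following Moyua and Vega \cite{MV08}. Matching counterexamples were found recently by Cen, Gao, and Zhang \cite{CGZ26} and by Gottlieb Fenves and Tan \cite{GT26}.

The non-elliptic periodic problem has remained open. Eceizabarrena and Yu \cite{EY24} proved that $s\geq n/(2(n+1))$ is necessary for every nonsingular polynomial symbol, and the example of \cite{RVV06}, carried over to the torus, gives $s\geq1/2$. In the other direction, the sharp Strichartz estimates for indefinite forms \cite{BD17} and the argument of \cite{MV08} give sufficiency of $s>n/(n+1)$ when $m=1$. When $m\geq2$ they give nothing beyond the trivial range $s>1$. We know of no better bounds in the literature. Our main result closes these gaps.

\begin{thm}\label{thm:main}
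Let $P$ be as in \eqref{eq:P} with $m\geq1$. Define $s_P=(n-1)/n$ if $m=1$, and $s_P=1$ if $m\geq2$.
\begin{enumerate}
\item[(i)] If $s>s_P$, then $\|\sup_t|T_t^Pf|\|_{L^2(\T^n)}\ll_s\|f\|_{H^s(\T^n)}$, and \eqref{eq:conv} holds.
\item[(ii)] If $0\leq s<s_P$, then there are $f\in H^s(\T^n)$ and times $t_j\to0^+$ such that $\limsup_j|T_{t_j}^Pf(x)|=\infty$ for a.e. $x$.
\end{enumerate}
\end{thm}

Thus on the torus, unlike on $\R^n$, the non-elliptic threshold depends on both the dimension and the signature. For example, the three forms in four variables with $m=0,1,2$ have thresholds $2/3$, $3/4$ and $1$. We do not decide the endpoint $s=s_P$.

For $m=1$ the threshold lies strictly below the exponent supplied by the sharp Strichartz estimate, which is an $L^{2(n+1)/(n-1)}$ bound with a loss of $N^{1/(n+1)+\eps}$ at frequency $N$. We derive (i) from the following finer statement.

\begin{thm}\label{thm:split}
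Let $m=1$, $p=2n/(n-1)$ and $r=2n/(n-2)$, with $r=\infty$ if $n=2$. Suppose that $\hat f$ is supported in $[-N,N]^n$. Then for each $\eps>0$ one can write $T_t^Pf(x)=u'(x,t)+u''(x,t)$ with
\[
\|u'\|_{L^p(\T^{n+1})}\ll_\eps N^{\eps}\|f\|_2,\qquad \|u''\|_{L^r(\T^{n+1})}\ll_\eps N^{1/n+\eps}\|f\|_2.
\]
\end{thm}

\subsection{Method of proof}
The counterexamples start from the principle that Chu \cite{Chu26} draws from \cite{RVV06}. If the frequencies lie on a line along which $P$ is affine with nonzero slope, then the solution is transported without dispersing, and $t$ can be chosen to bring its peak to the point $x$. On the torus this principle gives more, for two reasons. A linear flow can fill out several dimensions, so the line may be replaced by a higher-dimensional set. Also, at times with denominator $q$, the symbol need only be affine modulo $q$. We obtain the following.

\begin{thm}\label{thm:example}
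Let $m\geq1$. For arbitrarily large $N$ there are a trigonometric polynomial $f\neq0$ with frequencies of size $O(N)$ and a finite set $\mathcal T\subset(0,1]$ such that
\[
\max_{t\in\mathcal T}|T_t^Pf(x)|\gg N^{s_P}\|f\|_2\qquad\text{for every }x\in\T^n.
\]
\end{thm}

To prove Theorem \ref{thm:split}, we show that the lines on which $P$ is affine are the only source of loss. First we prove an $L^p$ estimate with loss $N^\eps$ on the set where many pieces of the solution, with frequencies in general position, are large at once. Suppose that this set has density $\rho$, that it carries a fraction $\gamma$ of the $L^2$ mass, and that $\varphi$ is the product over all scales of its densities along the directions in which the pieces travel. Approximating $P$ by an affine function at each scale gives roughly $\gamma\leq\varphi$. Curvature gives roughly $\gamma^2\leq\rho/\varphi^{n-2}$. Hence $\gamma^n\leq\rho$, which is the $L^p$ estimate. When no such pieces exist, the frequencies concentrate near hyperplanes. There we induct on scales using Lorentz transformations, until only null lines remain.

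The closest earlier estimates concern $n=2$. They are the bilinear $\ell^2$ decoupling of Demeter and Wu \cite{DW25}, who ask about higher dimensions, and the decoupling into flat boxes of Guth, Maldague, and Oh \cite{GMO24}. We use the broad--narrow method of Bourgain and Guth \cite{BG11,Bou13}. The choice of scale in Lemma \ref{lem:step} is modelled on the iteration in \cite{BD15}, and its weighted form is in the spirit of \cite{DGLZ18,DZ19,CIW24}. Rescaling along null directions appears in the work of Lee \cite{Lee06} and Vargas \cite{Var05}.

\subsection{Outline of paper}
We construct the counterexamples in \S\ref{sec:ex} and collect tools in \S\ref{sec:tools}. The estimate for pieces in general position is in \S\ref{sec:broad}, and Theorem \ref{thm:split} is proved in \S\ref{sec:split}. We deduce Theorem \ref{thm:main} in \S\ref{sec:main}.

\subsection{Notation}
We write $A\ll B$ if $|A|\leq CB$, where the constant may always depend on $n$. The distance from $\alpha\in\R$ to $\Z$ is $\|\alpha\|$. Points of $\R^{n+1}$ are written $z=(x,t)$. A flat is an affine subspace of $\R^n$. For $K$ a power of $2$, $\cD_K$ is the set of dyadic cubes $\tau\subset\R^n$ of side $1/K$, and $c_\tau$ is the centre of $\tau$. If $F=\sum_\xi F_\xi$ is a sum indexed by points of $\R^n$, then $F_\tau=\sum_{\xi\in\tau}F_\xi$.

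\section{The counterexamples}\label{sec:ex}

We prove Theorem \ref{thm:example}. In both cases $f$ has Fourier coefficient $1$ on a set of $\asymp N^{2s_P}$ frequencies and $0$ elsewhere. It suffices to find for each $x$ a time at which $|T_t^Pf(x)|$ is comparable to the number of frequencies. We use the fact that $|\sum_{0\leq j<M/4}e(j\alpha)|\gg M$ when $\|\alpha\|\leq1/M$.

\subsection{The case $m\geq2$}
Reorder the variables so that $P$ begins with $X_1^2-X_2^2+X_3^2-X_4^2$. Take the frequencies $k=(j+N,j,l+1,l,0,\dots,0)$ with $0\leq j,l<N/4$. Then $P(k)=2Nj+2l+N^2+1$. At time $t=a/(2N^2)$, the part of the phase that depends on $j,l$ is
\[
j(x_1+x_2+a/N)+l(x_3+x_4+a/N^2).
\]
Write $a=a_0+Na_1$. Choose $1\leq a_0\leq N$ to bring the first bracket within $1/N$ of an integer. Then choose $0\leq a_1<N$ to do the same for the second.

\subsection{The case $m=1$}
We combine a null line with arithmetic progressions, as Bourgain \cite{Bou16} combined a wave packet with them. Let $H$ be a large odd integer, and put $N=H^n$, $D=H^{n-1}$ and $c=H^{n-2}+1$. Note that $c$ is coprime to $H$. Take the frequencies
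\[
k_1=j+c,\qquad k_n=j,\qquad k_i=Dl_i+H^{i-2}\quad(2\leq i\leq n-1),
\]
with $0\leq j<N/4$ and $0\leq l_i<H/4$. There are $\asymp H^{2n-2}=N^{2s_P}$ of them, and
\[
P(k)\equiv 2cj+\sum_i2DH^{i-2}l_i+\text{const}\pmod{D^2}.
\]
Given a residue $a$ modulo $D^2$, let $t=a'/D^2\in(0,1]$ with $2a'\equiv a$. Modulo $1$ and a term independent of $j$ and the $l_i$, the phase is
\[
j\Big(x_1+x_n+\frac{ca}{D^2}\Big)+\sum_{i=2}^{n-1}l_i\Big(Dx_i+\frac{a}{H^{n+1-i}}\Big).
\]
Write $a=a_0+a_1H+\cdots+a_{n-2}H^{n-2}+Da_*$ with $0\leq a_i<H$ and $0\leq a_*<D$. The fractional part of $a/H^{n+1-i}$ lies in $[a_{n-i}/H,(a_{n-i}+1)/H)$. So we can fix $a_1,\dots,a_{n-2}$ such that $\|Dx_i+a/H^{n+1-i}\|\leq1/H$ for all $i$, whatever $a_0$ and $a_*$ are.

As $a_*$ varies, $ca_*/D$ runs through all multiples of $1/D$ modulo $1$. The $H$ numbers $ca_0/D^2$ have spacing $c/D^2\leq2/N$, and $Hc/D^2\geq1/D$. Hence some choice of $a_0,a_*$ gives $\|x_1+x_n+ca/D^2\|\leq1/N$. This proves Theorem \ref{thm:example}. \qed

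\section{Preliminary estimates}\label{sec:tools}

From here until \S\ref{sec:two}, let $m=1$ and $n\geq3$. Put $J=\operatorname{diag}(1,\dots,1,-1)$ and $B(\xi,\xi')=J\xi\cdot\xi'$. The form $P$ does not vanish identically on any two-dimensional subspace. A \emph{null direction} is a vector $v=(v',1)$ with $|v'|=1$. A \emph{null hyperplane} with direction $v$ is a set $\{B(v,\xi)=\text{const}\}$; it is a union of lines parallel to $v$. Let $\Gamma$ be the graph of $P$ over a ball of radius $O(1)$. We freely use Galilean transformations to translate $\xi$.

\subsection{Weights}
For a symmetric convex body $Y\subset\R^{n+1}$, let $|\cdot|_Y$ be its norm and $Y^\circ$ its polar. Put $w_Y=(1+|z|_Y)^{-D}$ and $\Phi_Y=w_Y/|Y|$. For a translate of $Y$ the weight $w_Y$ is translated too. The exponent $D$ is large and depends only on $n$. As usual it may change from one occurrence to the next: an inequality holds with any prescribed $D$ on the right, provided that $D$ is large enough on the left. For instance, $\Phi_Y*\Phi_{Y'}\ll\Phi_{Y'}$ if $Y\subset O(1)Y'$. We use three standard facts.

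\emph{Local constancy.} If $\hat F$ is supported in a translate of $O(1)Y^\circ$, then $|F|^2\ll|F|^2*\Phi_Y$. If $\hat F$ is supported in a ball of radius $O(1)$, put
\[
F^*(z)=\sup_y|F(z+y)|(1+|y|)^{-D_0},
\]
where $D_0=D_0(n)$ is large compared with every $D$. Then $F^*$ is essentially constant on unit cubes, and $(F^*)^q\ll|F|^q*\Phi_{[-1,1]^{n+1}}$ for $1/n\leq q\leq r$.

\emph{Local orthogonality.} If the sets $\operatorname{supp}\hat F_j+Y^\circ$ have bounded overlap, then $\int w|\sum F_j|^2\ll\sum\int w|F_j|^2$ for every weight with $w(z+y)\ll(1+|y|_Y)^{O(1)}w(z)$.

\emph{Reproducing kernels.} If $\hat F$ is supported in a box, then $F=\psi*F$, where $\|\psi\|_1\ll1$ and $\hat\psi$ is supported in the doubled box.

For $\tau\in\cD_K$ define the tube
\[
\Theta_\tau=\{(x,t):|x+2tJc_\tau|_\infty\leq K,\ |t|\leq K^2\}.
\]
The $O(K^{-2})$-neighbourhood of $\Gamma$ over $\tau$ lies in a translate of $O(1)\Theta_\tau^\circ$.

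\subsection{Multilinear restriction and decoupling}
We use the theorem of Bennett, Carbery, and Tao \cite{BCT06} in the following form. Let $P_0$ be a nondegenerate quadratic polynomial on $\R^d$. Let $S_0,\dots,S_d$ be bounded sets such that every simplex with one vertex in each $S_i$ has volume at least $\vartheta$. Let $\hat G_i$ be supported within $O(1/K)$ of the graph of $P_0$ over $S_i$. Then for every cube $Y\subset\R^{d+1}$ of side $K$, every $2\leq q\leq2(d+1)/d$ and every $\eta>0$,
\begin{equation}\label{eq:BCT}
\Big(\frac1{|Y|}\int_Y\prod_i|G_i|^{\frac q{d+1}}\Big)^{2/q}\ll_\eta\vartheta^{-C}K^\eta\prod_i\Big(\frac1{|Y|}\int|G_i|^2w_Y\Big)^{\frac1{d+1}}.
\end{equation}
Here $C=C(d)$, and the bound is uniform for $P_0$ in compact families. The power of $\vartheta$ follows from the case $\vartheta\asymp1$ by cutting the $S_i$ into pieces of size $\vartheta^{O(1)}$ and applying a linear map that makes the normals orthonormal. By local constancy, $|G_i|$ may be replaced by $G_i^*$ on the left.

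The decoupling theorem \cite{BD15} for a positive definite form in $n-2$ variables states that
\begin{equation}\label{eq:BD}
\Big\|\sum_jG_j\Big\|_q\ll_\eta K^\eta\Big(\sum_j\|G_j\|_q^2\Big)^{1/2},\qquad2\leq q\leq r,
\end{equation}
if the $\hat G_j$ are supported within $O(K^{-2})$ of its graph, over boundedly overlapping balls of radius $O(1/K)$. By Fubini's theorem and Minkowski's inequality, the $G_j$ may depend on further variables.

\begin{lemma}\label{lem:dec}
Let $\hat G_j$ be supported within $O(K^{-2})$ of $\Gamma$, over boundedly overlapping sets $S_j$.
\begin{enumerate}
\item[(a)] Let $\Pi$ be a null hyperplane with direction $v$. If each $S_j$ is the part of a tube of radius $\asymp1/K$ about a line in $\Pi$ parallel to $v$ that lies within $O(K^{-2})$ of $\Pi$, then \eqref{eq:BD} holds.
\item[(b)] If the $S_j$ are balls of radius $\asymp1/K$ within $O(1/K)$ of any one hyperplane, then \eqref{eq:BD} holds for $q=r$ with an additional factor $K^{1/n}$.
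\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we may assume $\Pi=\{\xi_1=\xi_n\}$. Then $P=\xi_2^2+\cdots+\xi_{n-1}^2+O(K^{-2})$ on the $S_j$, and we freeze $x_1,x_n$.

For (b), the hyperplane makes an angle $\gg1$ with the level sets of one of the functions $\xi_n$ and $\xi_n+\xi_1/2$. Group the balls into $O(K)$ slabs according to the value of that function. Interpolation between $L^2$ and $L^\infty$ separates the slabs at a cost of $K^{1/2-1/r}=K^{1/n}$. After a translation, each group lies within $O(1/K)$ of an $(n-2)$-dimensional subspace on which $P(\xi)\gg|\xi|^2$. If $\xi'$ is the $B$-orthogonal projection of $\xi$ to this subspace, then $P(\xi)=P(\xi')+O(K^{-2})$. So \eqref{eq:BD} applies to the group.
\end{proof}

\subsection{A broad--narrow decomposition}
Given $0<\theta<1$, let $\beta$ range over the dyadic cubes of one fixed side $\asymp c\theta^n$, where $c=c(n)$ is small. Call $\beta_0,\dots,\beta_A$ \emph{$(d,\theta)$-spread} if the centres of any $d+1$ of them span a $d$-simplex of volume at least $\theta^d/d!$. The volume remains $\gg\theta^d$ when the vertices move within the cubes $4\beta_i$.

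\begin{lemma}\label{lem:BN}
Let $1\leq d\leq n$ and $A\geq d$. Let $F=\sum_\beta F_\beta$, where $\hat F_\beta$ is supported in $2\beta\times\R$ and in a ball of radius $O(1)$. For each cube $\Omega\subset\R^{n+1}$ of side $R\geq1$ there are $O_A(1)$ Fourier multipliers $\cM$ in the variable $x$ such that on $\Omega$,
\[
|F|\ll_A\sum_{\cM}|\cM F|+(R/\theta)^{C}\max\,\min_{0\leq i\leq A}F_{\beta_i}^*.
\]
Here $C=C(n)$, and the maximum is over $(d,\theta)$-spread tuples. The symbol of each $\cM$ is supported within $3\theta$ of a flat of dimension less than $d$. Its kernel is a measure $\kappa$ with $\int(1+\theta|x|)^{D_0}\,d|\kappa|\ll_A1$.
\end{lemma}

\begin{proof}
Fix $z_0\in\Omega$, and let $\beta_0$ maximize $F_\beta^*(z_0)$. Given $\beta_0,\dots,\beta_{j-1}$, consider the flats spanned by at most $d$ of their centres. Let $\beta_j$ maximize $F_\beta^*(z_0)$ among the cubes whose centres are at distance at least $\theta$ from all these flats. Stop when there is no such cube, or when $\beta_A$ has been chosen. In the second case the tuple is spread.

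Let $V_1,V_2,\dots$ be the flats used at the last step. Let $\chi_l$ be a smooth function of $\operatorname{dist}(\xi,V_l)/\theta$ that equals $1$ within $2\theta$ of $V_l$ and $0$ beyond $3\theta$. Take the symbols $\chi_l\prod_{l'<l}(1-\chi_{l'})$. The remaining symbol $\prod_l(1-\chi_l)$ annihilates $F_\beta$ unless $\beta$ was eligible at the last step, in which case $F_\beta^*(z_0)\leq\min_iF_{\beta_i}^*(z_0)$. Summing over these $\beta$ and moving from $z_0$ to $z\in\Omega$ costs a power of $R/\theta$.
\end{proof}

\section{Bounding the broad part}\label{sec:broad}

\begin{prop}\label{prop:broad}
For every $\eps>0$ there is $A=A(n,\eps)$ with the following property. Let $\Xi\subset[-1,1]^n$ be $\delta$-separated, where $\delta\leq1$. Let $U=\sum_{\xi\in\Xi}a_\xi e(\xi\cdot x+P(\xi)t)$ with $\|a\|_2=1$, and let $\beta_0,\dots,\beta_A$ be $(n,\theta)$-spread. Then the average of $\min_i(U_{\beta_i}^*)^p$ over any sufficiently large cube is $O_{\eps,\theta}(\delta^{-\eps})$.
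\end{prop}

Fix a large integer $b$, and put $A=b$. After decreasing $\delta$ by a bounded factor, we may assume that for some large power of two $H$,
\[
S=H^{b2^b},\qquad\delta=S^{-b^2}.
\]
Let $\cK=\{H\}\cup\{H^{b2^i}:0\leq i<b\}$. In this section $C$ depends only on $n$, while implied constants may also depend on $b$ and $\theta$. We write $X\les Y$ if $X\ll_\eta H^\eta Y$ for every $\eta>0$.

\subsection{One step in scale}
Call $e_1,\dots,e_{2n-1}\in\R^n$ a \emph{frame} if $|e_i|\ll1$ and any $n$ of them have determinant $\gg1$ in absolute value. For a set $I$ of indices, put
\[
Y_{I,K}=[-1,1]^{n+1}+\Big\{\sum_{i\in I}y_i(e_i,0):|y_i|\leq K\Big\}.
\]

\begin{lemma}\label{lem:step}
Let $F=\sum_\xi F_\xi$ be a finite sum of Schwartz functions, where $\xi\in[-1,1]^n$ and $\hat F_\xi$ is supported within $S^{-2}$ of $(\xi,P(\xi))$. Let $\mu$ be a sum of $H^{O(1)}$ unit point masses, and put $\mu_1(z)=\mu(z+[-1,1]^{n+1})$. Suppose that for each $K\in\cK$ there are $\varphi_K>0$ and a frame such that
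\begin{equation}\label{eq:hyp}
\mu_1\les\varphi_K^{-|I|}\,\mu*\Phi_{Y_{I,K}}\qquad\text{whenever }|I|\in\{n-2,n\}.
\end{equation}
Fix $M>0$, and put $W_\tau=\mu*\Phi_{\Theta_\tau}+H^{-M}$. Then
\[
\int\mu_1^{1/2}|F|^2\les\sum_{K\in\cK}K^{C/b}\varphi_K^{1-n/2}\sum_{\tau\in\cD_K}\int W_\tau^{1/2}|F_\tau|^2.
\]
\end{lemma}

\begin{proof}
Tile $\R^{n+1}$ by cubes $\Omega$ of side $H^2$. On each of them apply Lemma \ref{lem:BN}, with $(n,n,1/H)$ in place of $(d,A,\theta)$.

\emph{The narrow terms.} Let $K=H$ and $G=\cM F$, with frequencies within $3/K$ of a hyperplane parallel to a subspace $V_0$. We claim that for some $I$ with $|I|=n-2$, the equations $e_i\cdot\xi=0$ for $i\in I$ cut out in $V_0$ a line $\R u$ with $P(u)\neq0$. Indeed, at most $n-1$ of the $e_i$ annihilate a given nonzero vector. So we can lower the dimension one step at a time until we reach a plane. The plane contains at most two null lines, and one of the $2n-1$ vectors annihilates neither the plane nor either of these lines. By compactness, we may choose $I$ so that the equations are uniformly independent on $V_0$ and $|P(u)|\gg1$ for $|u|=1$.

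Put $w=w_\Omega(\mu*\Phi_{Y_{I,K}})^{1/2}$. By \eqref{eq:hyp} and local orthogonality,
\begin{equation}\label{eq:lines}
\int_\Omega\mu_1^{1/2}|G|^2\les\varphi_K^{1-n/2}\sum_\ell\int w|G_\ell|^2.
\end{equation}
Here $G_\ell$ is the sum of those $G_\tau=\cM F_\tau$, $\tau\in\cD_K$, for which $(e_i\cdot c_\tau)_{i\in I}$ lies in a given cube of side $1/K$. In each such group $c_\tau=c+ju/K+O(1/K)$, with $O(1)$ cubes $\tau$ for each integer $j$.

We now use the $L^4$ argument of Fefferman and C\'ordoba. A Whitney decomposition in $(j,j')$ writes $|G_\ell|^2$ as a sum of terms $G_Q\overline{G_{Q'}}$. Here $Q,Q'$ are dyadic intervals of length $h$ at distance $\asymp h$ (or $O(1)$ if $h=1$), and each interval occurs $O(1)$ times. Translate so that $c=0$ and $|j|,|j'|\ll h$. The frequencies of $G_\tau\overline{G_{\tau'}}$ are then of the form
\[
\Big(\frac{(j-j')u+O(1)}K,\ \frac{(j^2-j'^2)P(u)+O(h)}{K^2}\Big).
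\]
These boxes have bounded overlap, because $|P(u)|\gg1$. Let $Y$ be a translate of $[-K,K]^n\times[-K^2/h,K^2/h]$. Cauchy--Schwarz, local orthogonality and local constancy give
\[
\int_Yw|G_QG_{Q'}|\ll\Big(\frac1{|Y|}\int_Yw^2\Big)^{1/2}\sum_{\tau\in Q\cup Q'}\int|G_\tau|^2w_Y.
\]
Sum over a tiling by such $Y$. Each $Y$ lies in a translate of $O(1)\Theta_\tau$, so local constancy on $\Theta_\tau$ and Cauchy--Schwarz bound the sum by $\sum_\tau\int(w^2*\Phi_{\Theta_\tau})^{1/2}|G_\tau|^2$. There are $O(\log K)$ values of $h$. Finally,
\[
(w^2*\Phi_{\Theta_\tau})^{1/2}\ll w_\Omega W_\tau^{1/2},\qquad|G_\tau|^2\ll|F_\tau|^2*\Phi_{\Theta_\tau}.
\]
Hence the sum of \eqref{eq:lines} over $\Omega$ is bounded by the term $K=H$ in the lemma.

\emph{The broad term.} At a cost of $H^C$ we fix the tuple $\beta_0,\dots,\beta_n$. We must bound the sum over unit lattice cubes $q$ of $\mu(q)^{1/2}\int_q\prod_i(F_{\beta_i}^*)^{2/(n+1)}$. At a logarithmic cost we restrict to the union $X$ of the cubes with $\omega\leq\mu(q)<2\omega$.

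For $q\subset X$, let $\sigma_K(q)$ be the density of $X$ in the dyadic cube of side $K$ containing $q$. The $b+1$ numbers $-\log\sigma_K(q)/\log K$, for $K=H^{b2^i}$ and $0\leq i\leq b$, lie in $[0,n+1]$. They cannot decrease by more than $(n+1)/b$ at every step. So for some $K\in\cK\setminus\{H\}$,
\begin{equation}\label{eq:double}
\sigma_{K^2}(q)\leq K^{2(n+1)/b}\sigma_K(q)^2.
\end{equation}
Let $X'\subset X$ be the union of the cubes with a given such $K$ and with $\sigma\leq\sigma_K(q)<2\sigma$. It suffices to treat one $X'$.

Consider any functions $G_i=\sum_{\tau\in\cD_K,\,\tau\subset\beta_i}G_\tau$, with $\hat G_\tau$ supported in $(c_\tau,P(c_\tau))+O(1)\Theta_\tau^\circ$. Put
\[
\cI=\int_{X'}\prod_i(G_i^*)^{\frac2{n+1}},\qquad N_\alpha(G_i)=\sum_{\tau\subset\beta_i}\int W_\tau^\alpha|G_\tau|^2,\qquad N_\alpha=\prod_iN_\alpha(G_i)^{\frac1{n+1}}.
\]
We claim the three bounds
\begin{equation}\label{eq:three}
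\cI\les\omega^{-1}\varphi_K^{-n}N_1,\qquad
\cI\les H^C\omega^{-1}\sigma^{-\frac n{n+1}}N_1,\qquad
\cI\les H^CK^{2/b}\sigma^{\frac2{n+1}}N_0.
\end{equation}

For the first, \eqref{eq:hyp} with $|I|=n$ gives $1_{X'}\les\omega^{-1}\varphi_K^{-n}\mu*\Phi_{Y_{I,K}}$. The body $Y_{I,K}$ is comparable to $[-K,K]^n\times[-1,1]$. So H\"older's inequality, local orthogonality and local constancy give the bound.

For the second, let $Y$ be a dyadic cube of side $K$ that meets $X'$. H\"older's inequality and \eqref{eq:BCT} bound its contribution by
\[
\les H^C\sigma^{\frac1{n+1}}\prod_i\Big(\int|G_i|^2w_Y\Big)^{\frac1{n+1}}.
\]
Since $\mu(Y)\geq\omega\sigma|Y|$, we have $\sum_Yw_Y\ll(\omega\sigma)^{-1}\mu*\Phi_{[-K,K]^{n+1}}$. Sum over $Y$ by H\"older's inequality, and again use local orthogonality and local constancy.

For the third, apply H\"older's inequality and \eqref{eq:BCT} on dyadic cubes of side $K^2$. In these the density of $X'$ is controlled by \eqref{eq:double}. To sum, use only that the weights have bounded sum.

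Now take the geometric mean of \eqref{eq:three} with exponents $\frac{n-2}{2n}$, $\frac1n$ and $\frac12$. The powers of $\sigma$ cancel. Since $H\leq K^{1/b}$, we obtain
\begin{equation}\label{eq:mean}
\omega^{1/2}\cI\les K^{C/b}\varphi_K^{1-n/2}(N_0N_1)^{1/2}.
\end{equation}

It remains to replace $(N_0N_1)^{1/2}$ by $N_{1/2}$. For each $\tau$, tile $\R^{n+1}$ by translates $\Theta$ of $\Theta_\tau$. Take a Schwartz partition of unity $\chi_\Theta$ adapted to the tiling, with Fourier support in $\Theta_\tau^\circ$. For dyadic $y$, let $F_\tau^{y}$ be the sum of $\chi_\Theta F_\tau$ over the tiles at whose centre $y\leq W_\tau<2y$, and let $F_\beta^y=\sum_{\tau\subset\beta}F_\tau^y$. Only $O(\log H)$ values of $y$ occur. The weight $W_\tau$ varies at most polynomially on the scale of $\Theta_\tau$, and $\chi_\Theta$ decays rapidly. Therefore
\[
N_0(F_\beta^y)\ll y^{-1/2}N_{1/2}(F_\beta),\qquad N_1(F_\beta^y)\ll y^{1/2}N_{1/2}(F_\beta).
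\]
Apply \eqref{eq:mean} with $G_i=F_{\beta_i}^{y_i}$, and sum over $y_0,\dots,y_n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:broad}}
Put $R=\delta^{-4}$. Let $1\leq\lambda\ll\delta^{-n/2}$, and let $E$ be the set of $z\in\Z^{n+1}\cap[-R,R]^{n+1}$ with $\min_iU_{\beta_i}^*(z)\geq\lambda$. Put $\rho=|E|/R^{n+1}$. We will show that
\begin{equation}\label{eq:weak}
\rho\les\delta^{-C/b}\lambda^{-p}.
\end{equation}
The proposition follows by summing over dyadic $\lambda$, translating the cube, and taking $b$ large.

Let $F_\xi=\chi(z/R)a_\xi e(\xi\cdot x+P(\xi)t)$, where $\chi$ is Schwartz, $|\chi|\geq1$ on $[-2,2]^{n+1}$, and $\hat\chi$ is supported in the unit ball. After shrinking $E$ by a factor $S^{Cb}=\delta^{-C/b}$, we can find $\tau_i\in\cD_S$ with $\tau_i\subset\beta_i$ such that
\begin{equation}\label{eq:large}
F_{\tau_i}^*\gg\lambda S^{-n}\quad\text{on }E,\qquad0\leq i\leq A.
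\end{equation}

\emph{Making $E$ uniform.} Let $\Delta$ range over the powers of $H$ in $[S,\delta^{-1}]$, let $K\in\cK$, and let $1\leq i\leq A$. Tile $\R^{n+1}$ by cubes of side $\Delta$, and also by translates of
\[
Z_{i,\Delta,K}=\{(x,t):|x+2tJc_{\tau_i}|_\infty\leq\Delta,\ |t|\leq\Delta K\}.
\]
The number $n_0$ of tilings is $O(1)$. Pigeonhole the points of $E$ according to the dyadic number of points in each tile containing them. This retains a fraction $\alpha\geq(\log H)^{-O(1)}$ of $E$. Then repeatedly empty any tile that has less than $\alpha/(2n_0)$ of its original points left. At most half of the retained points are lost.

We may therefore assume, up to factors $\les1$, that each occupied $\Delta$-cube contains $M_\Delta$ points of $E$, and that each occupied tile of shape $Z_{i,\Delta,K}$ contains $\varphi_{i,\Delta,K}KM_\Delta$ points. Here $K^{-1}\les\varphi_{i,\Delta,K}\les1$. Let $\varphi_{\Delta,K}$ be the $(2n-1)$-th largest of the $A$ numbers $\varphi_{i,\Delta,K}$.

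Let $\mu$ be counting measure on $E$, and let $E_\Delta$ be the $\Delta$-neighbourhood of $E$. For $\tau\in\cD_\Delta$, define
\[
\cI_1(\tau)=\sup_y\int_{E_\Delta}|F_\tau(z+y)|^2dz,\qquad
\cI_2(\tau)=\sup_y\int\Big(\frac{\mu(z+\Theta_\tau)}{|\Theta_\tau|}\Big)^{1/2}|F_\tau(z+y)|^2dz.
\]
The suprema absorb the tails of the weights $\Phi_Y$, each of which is dominated by a rapidly convergent sum of translates of $1_Y/|Y|$. In the next two estimates, $\tau'$ ranges over the cubes of $\cD_{\Delta K}$ inside $\tau$.

\emph{Transport.} We claim that
\begin{equation}\label{eq:rec1}
\cI_1(\tau)\les\varphi_{i,\Delta,K}\sum_{\tau'}\cI_1(\tau')\qquad\text{if }\tau\subset\tau_i,\ 1\leq i\leq A.
\end{equation}
Since $K\leq S$, on $2\tau$ the symbol $P$ is within $O(1/(\Delta K))$ of an affine function with gradient $2Jc_{\tau_i}$. Hence $|F_\tau|^2\ll|F_\tau|^2*\Phi_Z$, where $Z=Z_{i,\Delta,K}$. By uniformity, a translate of $O(1)Z$ meets $\les\varphi_{i,\Delta,K}K$ occupied $\Delta$-cubes. So $1_{E_\Delta}*1_Z/|Z|\les\varphi_{i,\Delta,K}$, and this function is supported in $E_{O(\Delta K)}$. Local orthogonality on cubes of side $\Delta K$ now gives \eqref{eq:rec1}.

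\emph{Curvature.} We claim that, for any fixed $M$,
\begin{equation}\label{eq:rec2}
\cI_2(\tau)\les\sum_{K\in\cK}K^{C/b}\varphi_{\Delta,K}^{1-n/2}\sum_{\tau'}\cI_2(\tau')+H^{-M}\qquad\text{if }\tau\subset\tau_0.
\end{equation}
This is Lemma \ref{lem:step} after the parabolic rescaling that takes $\Theta_\tau$ to $[-1,1]^{n+1}$, once we have checked \eqref{eq:hyp}. Given $K$, take $2n-1$ indices with $\varphi_{i,\Delta,K}\geq\varphi_{\Delta,K}$. Put $e_i=2J(c_\tau-c_{\tau_i})$. These vectors form a frame, because the $\beta_i$ are spread.

The set $E\cap(z+\Theta_\tau)$ contains $\ges\mu(z+\Theta_\tau)/M_\Delta$ points that are $\Delta$-separated. From any point of $E$ we can reach $\ges\varphi_{\Delta,K}K$ points of $E$, again $\Delta$-separated, by a move in $O(1)Z_{i,\Delta,K}$. Start at one of the former points and make one move for each $i\in I$. As $|I|\leq n$, the axes of $\Theta_\tau$ and of these $Z_{i,\Delta,K}$ are uniformly linearly independent. So only $O(1)$ paths end in a given $\Delta$-cube, and each cube reached contains $\ges M_\Delta$ points of $E$. Since $\Delta K\leq\Delta^2$, all these cubes lie in
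\[
z+O(1)\Big(\Theta_\tau+\Big\{\sum_{i\in I}y_i(e_i,0):|y_i|\leq\Delta K\Big\}\Big).
\]
This set therefore has $\mu$-measure $\ges(\varphi_{\Delta,K}K)^{|I|}\mu(z+\Theta_\tau)$. After rescaling, this gives \eqref{eq:hyp}.

\emph{Iteration.} Put $\gamma=\lambda^2\rho$. By \eqref{eq:large} and local constancy, $\cI_2(\tau_0)$ and each $\cI_1(\tau_i)$ are $\gg S^{-C}\gamma R^{n+1}$. If $\Delta\geq\delta^{-1}$, then each $\tau\in\cD_\Delta$ contains $O(1)$ frequencies, so $|F_\tau|^2\ll\|a1_\tau\|_2^2|\chi(z/R)|^2$. At such a scale,
\[
\sum_\tau\cI_1(\tau)\ll R^{n+1},\qquad\sum_\tau\cI_2(\tau)\ll\rho^{1/2}R^{n+1},
\]
the second bound by Cauchy--Schwarz.

Iterate \eqref{eq:rec2} from $\Delta_0=S$ until the scale reaches $\delta^{-1}$. This takes $O(1)$ steps and produces $O(1)$ sequences $\Delta_{j+1}=\Delta_jK_j$, each with $\prod K_j\leq\delta^{-1}$. For one of them, with $\varphi=\prod_j\varphi_{\Delta_j,K_j}\ges\delta$, we get
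\[
\gamma\les\delta^{-C/b}\varphi^{1-n/2}\rho^{1/2}.
\]
Iterating \eqref{eq:rec1} along the same sequence gives $\gamma\les S^C\prod_j\varphi_{i,\Delta_j,K_j}$ for each $1\leq i\leq A$. Multiplying these inequalities gives $\gamma^A\les S^{CA}\varphi^{A-2n}$, and hence
\[
\gamma\les\delta^{-C/b}\varphi.
\]
Eliminating $\varphi$ yields $\gamma^{n/2}\les\delta^{-C/b}\rho^{1/2}$, which is \eqref{eq:weak}. \qed

\section{Proof of Theorem \ref{thm:split}}\label{sec:split}

Call a finite subset of $\Z^n$ \emph{$(L,\nu)$-admissible} if there are $\xi_0\in\R^n$ and a real linear map $g$ preserving $P$ such that the image $\Xi$ of the set under $k\mapsto(gk-\xi_0)/L$ lies in $[-1,1]^n$ and is $1/\nu$-separated. Put
\[
\Psi(y)=\min\{y^p,(\nu^{-1/n}y)^r\}.
\]
This function is increasing, and $\Psi(y+y')\ll\Psi(y)+\Psi(y')$.

\begin{prop}\label{prop:ind}
For $0<\eps<1$ there is $C_\eps$ with the following property. Let $L\geq1$, let $a$ be supported on an $(L,\nu)$-admissible set with $\|a\|_2=1$, and let $u=\sum_ka_ke(k\cdot x+P(k)t)$. Then
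\[
\int_{\T^{n+1}}\Psi(|u|/\Lambda)\leq1,\qquad\text{where }\Lambda=C_\eps L^\eps(1+\nu)^\eps.
\]
\end{prop}

Splitting $u$ according to which term attains the minimum in $\Psi$ gives $u=u'+u''$ with $\|u'\|_p\leq\Lambda$ and $\|u''\|_r\leq\Lambda\nu^{1/n}$. So the case $L=\nu=N$ proves Theorem \ref{thm:split} for $n\geq3$.

We prove the proposition by induction on $\lceil\log_2L\rceil$. Suppose first that $L\leq L_0$, where $L_0=L_0(n,\eps)$ will be chosen below. If $\nu\leq1$ there are $O(1)$ frequencies, and $u$ is bounded. Otherwise split the support into $O_{L_0}(1)$ sets on which $|g(k-k')|<1$. On each, the integer $P(k-k')$ has absolute value less than $1$, so it vanishes. The differences then span a subspace on which $P=0$, so the set lies on a line and has $O(\nu)$ points. Hence $\|u\|_r\ll_{L_0}\nu^{1/2-1/r}=\nu^{1/n}$. This settles the case $L\leq L_0$ if $C_\eps$ is large.

Now let $L>L_0$, and index the coefficients by $\Xi$. A linear change of variables and multiplication by a unimodular function turn $u$ into $U=\sum_{\xi\in\Xi}a_\xi e(\xi\cdot x+P(\xi)t)$. They turn integrals over $\T^{n+1}$ into mean values of periodic functions on $\R^{n+1}$. We write $a_\pi$ for the restriction of $a$ to a set $\pi$.

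\subsection{Partitions of the frequencies}
We fix a small $\theta$, and then powers of two $K_0<K_1<\cdots<K_{n-1}$. Each is large in terms of the parameters before it, and all depend only on $n$ and $\eps$. Put $\theta_d=K_d^{-2}$.

Let $\cP_d$ be the partition of $\Xi$ by $\cD_{K_d}$. Its pieces come from $(\ell_\cP L,\nu_\cP)$-admissible sets, where $\ell_\cP=1/K_d$ and $\nu_\cP=\nu/K_d$.

We need one more partition, into tubes with null directions. The directions must be chosen once for the whole of $\R^{n+1}$. Write $K=K_0$. Say that $\tau\in\cD_K$ is \emph{near} a hyperplane if $c_\tau$ is within $n/K$ of it. Sort the cubes meeting $\Xi$ into $O(\log K)$ classes according to the dyadic size $\kappa$ of $\max(\|a_\tau\|_2^2,K^{-n})$. A class has $O(1/\kappa)$ cubes.

Within each class, repeatedly select a null hyperplane near as many remaining cubes as possible, and remove those cubes. Assign to them the direction of this hyperplane. Assign to them also the \emph{level} $h$, which is the power of two such that the number of cubes removed lies in $[h,2h)$. For a given class and level we have two facts:
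\begin{equation}\label{eq:greedy}
\begin{gathered}
\text{$O(1/(\kappa h))$ hyperplanes are selected;}\\
\text{every null hyperplane is near fewer than $2h$ of the cubes.}
\end{gathered}
\end{equation}
The second holds because all these cubes were present when the first hyperplane of the level was selected.

Partition the sphere of null directions into cells of diameter at most $\theta$, with $O(1)$ cells meeting any $\theta$-ball. We call the cells \emph{colours}. Each cube, and so each $\xi\in\Xi$, has the colour of its assigned direction. Partition the points of each colour by parallel tubes of width $\theta$ whose direction has that colour. Call the resulting partition $\cP_*$.

For a tube with direction $v=(v',1)$, consider the Lorentz transformation that multiplies $v$ by $\theta^{1/2}$, multiplies $(-v',1)$ by $\theta^{-1/2}$, and fixes their orthogonal complement. It maps the part of the tube in $[-1,1]^n$ into a ball of radius $O(\theta^{1/2})$. It shrinks distances by a factor of at most $\theta^{-1/2}$. So for $\cP=\cP_*$ the pieces are $(\ell_\cP L,\nu_\cP)$-admissible, with $\ell_\cP\asymp\theta^{1/2}$ and $\nu_\cP\asymp\nu$.

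\begin{lemma}\label{lem:count}
Let $\Pi$ be a null hyperplane with direction $v$. Let $\cS_1,\cS_2,\dots$ be disjoint sets of cubes near $\Pi$, whose colours are at distance at least $\theta$ from $v$. Suppose that each $\cS_j$ lies within $O(1/K)$ of a line parallel to $v$. Then the numbers $Z_j=\sum_{\tau\in\cS_j}\|a_\tau\|_2$ satisfy
\[
\sum_jZ_j^2\ll\theta^{-2}(\log K)^4.
\]
\end{lemma}

\begin{proof}
It suffices to prove the bound $O(\theta^{-2})$ for one class and one level. If $\tilde v$ is a null direction with $|v-\tilde v|\geq\theta$, then $|B(v,\tilde v)|\geq\theta^2/2$. So $O(\theta^{-2})$ cubes of $\cS_j$ are near a given hyperplane with direction $\tilde v$. By \eqref{eq:greedy}, $|\cS_j|\ll\theta^{-2}/(\kappa h)$ and $\sum_j|\cS_j|<2h$. Hence $\sum_jZ_j^2\ll\kappa\sum_j|\cS_j|^2\ll\theta^{-2}$.
\end{proof}

\subsection{Frequencies near a flat}
A \emph{system} $\mathbf F$ of width $\zeta$ consists of the following data. First, functions $F_\xi$ for $\xi\in\Xi$, with $\hat F_\xi$ supported within $\zeta$ of $(\xi,P(\xi))$. Second, for each piece $\pi$ of each of the partitions $\cP_*,\cP_0,\dots,\cP_{n-1}$, a splitting $\sum_{\xi\in\pi}F_\xi=F_\pi'+F_\pi''$. Put $F=\sum_\xi F_\xi$ and
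\[
\mathcal G_{\mathbf F}=\sum_\cP\sum_{\pi\in\cP}\|a_\pi\|_2^2\bigg[\Big(\frac{|F_\pi'|}{\ell_\cP^{\eps/2}\Lambda\|a_\pi\|_2}\Big)^p+\Big(\frac{|F_\pi''|}{\ell_\cP^{\eps/2}\Lambda\nu_\cP^{1/n}\|a_\pi\|_2}\Big)^r\bigg].
\]
We assume, as we may, that no $a_\xi$ vanishes. Since $\|a\|_2=1$, H\"older's inequality gives, for each partition and each $q\geq2$,
\begin{equation}\label{eq:holder}
\Big(\sum_\pi\|G_\pi\|_q^2\Big)^{q/2}\leq\sum_\pi\|a_\pi\|_2^{2-q}\|G_\pi\|_q^q.
\end{equation}
Applying a multiplier or a band-limited cutoff to all the functions in a system produces another system.

\begin{lemma}\label{lem:flat}
Let $0\leq d\leq n-1$. Let $\mathbf F$ be a system of rapidly decreasing functions, of width $\theta_d$. Suppose that $F_\xi=0$ unless $\xi$ is within $\theta_d$ of a $d$-dimensional flat $V$. Then
\begin{equation}\label{eq:flat}
\int_{\R^{n+1}}\Psi(|F|/\Lambda)\ll_\eps\int_{\R^{n+1}}\mathcal G_{\mathbf F}.
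\end{equation}
The implied constant is independent of $\theta$, the $K_j$ and $C_\eps$.
\end{lemma}

\begin{proof}
\emph{Null hyperplanes.} We first prove \eqref{eq:flat} when the width is at most $\theta_0$ and the relevant $\xi$ lie within $O(\theta_0)$ of a null hyperplane $\Pi$ with direction $v$.

Consider one of the $O(1)$ colours within $\theta$ of $v$. The functions $F_\pi$, for $\pi\in\cP_*$ of this colour, satisfy the hypothesis of Lemma \ref{lem:dec}(a) at scale $1/\theta$. Using reproducing kernels, write $F_\pi=\psi_\pi*F_\pi'+\psi_\pi*F_\pi''$. Both families on the right satisfy the same hypothesis. Apply the lemma to the first with $q=p$ and to the second with $q=r$, taking $\eta=\eps/4$. The loss is $O_\eps(\ell_{\cP_*}^{-\eps/2})$, so by \eqref{eq:holder} this colour obeys \eqref{eq:flat}.

Now group the cubes $\tau\in\cD_{K_0}$ of the other colours with $F_\tau\neq0$ into sets $\cS_j$ as in Lemma \ref{lem:count}, using $1/K_0$-separated lines in $\Pi$. Let $\psi_\tau$ be a reproducing kernel for the $O(\theta_0)$-neighbourhood of $\Gamma$ over the part of $2\tau$ within $O(\theta_0)$ of $\Pi$. For arbitrary functions $G_\tau$ and $2\leq q<\infty$,
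\[
\Big\|\sum_{\tau\in\cS_j}\psi_\tau*G_\tau\Big\|_q^q\ll Z_j^{q-2}\sum_{\tau\in\cS_j}\|a_\tau\|_2^{2-q}\|G_\tau\|_q^q.
\]
This follows by interpolating between orthogonality in $L^2$ and the $L^\infty$ bound $O(Z_j\max_\tau\|G_\tau\|_\infty/\|a_\tau\|_2)$. Lemma \ref{lem:dec}(a) at scale $K_0$ and H\"older's inequality then give, for $q\leq r$,
\[
\Big\|\sum_j\sum_{\tau\in\cS_j}\psi_\tau*G_\tau\Big\|_q^q\ll_\eps K_0^{q\eps/4}\Big(\sum_jZ_j^2\Big)^{q/2-1}\sum_\tau\|a_\tau\|_2^{2-q}\|G_\tau\|_q^q.
\]
By Lemma \ref{lem:count}, the factor in front of the last sum is at most $K_0^{q\eps/2}$ once $K_0$ is large in terms of $\theta$. Taking $(G_\tau,q)=(F_\tau',p)$ and $(F_\tau'',r)$ finishes the case of null hyperplanes. In particular it proves the case $d=0$.

\emph{Induction on $d$.} Let $d\geq1$, and let $V_0$ be the subspace parallel to $V$. Suppose that $B|_{V_0}$ has an eigenvalue of absolute value at most $\theta_0$. A corresponding unit eigenvector is within $O(\theta_0)$ of a null vector. Hence $V\cap[-2,2]^n$ lies within $O(\theta_0)$ of a null hyperplane, and we are done. So assume that there is no such eigenvalue.

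Apply Lemma \ref{lem:BN} with $(d,d,\theta_{d-1}/10)$ in place of $(d,A,\theta)$, on a tiling by cubes $\Omega$ of side $10/\theta_{d-1}$. Let $\chi_\Omega$ be a Schwartz cutoff adapted to $\Omega$, with $|\chi_\Omega|\geq1$ on $\Omega$ and Fourier support in the ball of radius $\theta_{d-1}/10$. Each system $\chi_\Omega\cM\mathbf F$ satisfies the hypotheses for $d-1$. By the bound on the kernel of $\cM$,
\begin{equation}\label{eq:narrow}
\int_\Omega\Psi(|\cM F|/\Lambda)\ll_\eps\int\mathcal G_{\chi_\Omega\cM\mathbf F}\ll\int\mathcal G_{\mathbf F}\,w_\Omega.
\end{equation}
Summing over $\Omega$ handles the narrow terms.

For the broad term, write $K=K_d$. We may lose any constant that depends on the parameters chosen before $K$, since it will be at most $K^{\eps/4}$. So fix a spread tuple with all $F_{\beta_i}\neq0$. Write $F_{\beta_i}=G_i'+G_i''$, where $G_i'=\sum\psi_\tau*F_\tau'$ and $G_i''=\sum\psi_\tau*F_\tau''$. The sums are over $\tau\in\cD_K$ inside $\beta_i$ with $F_\tau\neq0$, and $\psi_\tau$ is now a reproducing kernel for the $O(K^{-2})$-neighbourhood of $\Gamma$ over $2\tau$. Then
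\[
\min_iF_{\beta_i}^*\leq\prod_i\big((G_i')^*\big)^{\frac1{d+1}}+\sum_i(G_i'')^*.
\]
By Lemma \ref{lem:dec}(b), the last sum has $L^r$ norm $\ll_\eps K^{1/n+\eps/4}(\sum\|F_\tau''\|_r^2)^{1/2}$. This is acceptable by \eqref{eq:holder}, because $\nu_{\cP_d}=\nu/K$.

It remains to show that the product has $L^p$ norm $\ll K^{\eps/4}(\sum\|F_\tau'\|_p^2)^{1/2}$. This bound is unaffected by translating the factors separately, so by local constancy we may drop the stars. Restrict the functions to a plane $\{(x_0+Jy,t):y\in V_0,\ t\in\R\}$. In the coordinates $(y,t)$, the frequency $(\xi,P(\xi))$ becomes $(B(\xi,\cdot)|_{V_0},P(\xi))$. By the eigenvalue assumption, $\xi\mapsto B(\xi,\cdot)|_{V_0}$ is an affine bijection on $V$ with distortion at most $1/\theta_0$. So the restricted functions have frequencies within $O(1/K)$ of transverse pieces of a nondegenerate quadratic graph in $\R^{d+1}$.

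Since $d\leq n-1$, we have $p\leq2(d+1)/d$. On each cube $Y$ of side $K$ in the plane, \eqref{eq:BCT}, local orthogonality and H\"older's inequality give
\[
\int_Y\prod_i|G_i'|^{\frac p{d+1}}\ll K^{p\eps/4}\int\Big(\sum_\tau|\psi_\tau*F_\tau'|^2\Big)^{p/2}w_Y,
\]
where both integrals are taken in the plane. Sum over $Y$, integrate over the parallel planes, and use Minkowski's inequality.
\end{proof}

\subsection{Closing the induction}
We may assume that every $\ell_\cP\leq1/2$, and we take $L_0=\max_\cP\ell_\cP^{-1}$. The induction hypothesis applies to each piece $\pi$. It gives $u_\pi=u_\pi'+u_\pi''$ with
\[
\|u_\pi'\|_p\ll\ell_\cP^\eps\Lambda\|a_\pi\|_2,\qquad\|u_\pi''\|_r\ll\ell_\cP^\eps\Lambda\nu_\cP^{1/n}\|a_\pi\|_2.
\]
After our change of variables, these splittings make $U$ into a system $\mathbf U$ of width $0$. The function $\mathcal G_{\mathbf U}$ is bounded and periodic, with mean value $O(\sum_\cP\ell_\cP^\eps)$.

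Let $A=A(n,\eps)$ be as in Proposition \ref{prop:broad}. Apply Lemma \ref{lem:BN} to $U$ with $(n,A,\theta_{n-1}/10)$ in place of $(d,A,\theta)$, on cubes of side $10/\theta_{n-1}$. By Lemma \ref{lem:flat} with $d=n-1$, the narrow terms obey \eqref{eq:narrow}, with a constant depending only on $n$ and $\eps$. To the broad term we apply $\Psi(y)\leq y^p$ and Proposition \ref{prop:broad} with $\delta=1/(1+\nu)$. Taking mean values, we obtain
\[
\int_{\T^{n+1}}\Psi(|u|/\Lambda)\leq C_1\sum_\cP\ell_\cP^\eps+C_2(1+\nu)^\eps\Lambda^{-p}.
\]
Here $C_1$ depends only on $n$ and $\eps$. The constant $C_2$ also depends on $\theta$ and the $K_d$, but not on $C_\eps$. Choose $\theta$ small and the $K_d$ large so that the first term is at most $1/2$. Then choose $C_\eps$ so that the second is at most $1/2$. This proves Proposition \ref{prop:ind}. \qed

\subsection{The special case $n=2$}\label{sec:two}
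Here the divisor argument used by Wang \cite{Wan12} for the $L^4$ Strichartz estimate suffices. Let $\|f\|_2=1$ and $u=T_t^Pf$. Expand $u^2=G+G_0$ as a sum over pairs of frequencies $k,k'$, where $G_0$ contains the pairs with $P(k-k')=0$. Each $k$ belongs to $O(N)$ such pairs, so $|G_0|\ll N$.

The values of $k+k'$ and $P(k)+P(k')$ determine $P(k-k')$. A nonzero integer of size $O(N^2)$ is a difference of two squares in $O_\eps(N^\eps)$ ways. So $\|G\|_2\ll_\eps N^\eps$ by Plancherel's theorem and Cauchy--Schwarz. Take $u'=u1_{\{|G|>N\}}$ and $u''=u-u'$. This completes the proof of Theorem \ref{thm:split}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Convergence}
Let $\hat f$ be supported in $[-N,N]^n$, and put $u=T_t^Pf$. The frequencies of $u$ in $t$ are $O(N^2)$. So $u$ is reproduced by convolution in $t$ with a de la Vall\'ee Poussin kernel, whose $L^{q'}$ norm is $O(N^{2/q})$. With $q=2$ this gives $\|\sup_t|u|\|_2\ll N\|f\|_2$ for every $m$. If $m=1$, Theorem \ref{thm:split} gives
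\[
\|\sup_t|u|\|_{L^p(\T^n)}\ll N^{2/p}\|u'\|_p+N^{2/r}\|u''\|_r\ll_\eps N^{\frac{n-1}n+\eps}\|f\|_2,
\]
because $2/p=2/r+1/n=(n-1)/n$.

For $f\in H^s$ with $s>s_P$, the maximal functions of the dyadic pieces of $f$ are therefore summable in $L^2$. This proves the maximal estimate. It also shows that for a.e. $x$ the dyadic partial sums converge uniformly in $t$. Their limit is continuous in $t$ and equals $f(x)$ at $t=0$, which proves (i).

\subsection{Divergence}
As in \cite{CGZ26,GT26}, we move the times towards $0$ by an integer dilation: the datum $f(qx)$ evolves into $(T_{q^2t}^Pf)(qx)$. Let $0\leq s<s_P$. Apply Theorem \ref{thm:example} with $N$ large, dilate by $q=j$, and multiply by a suitable constant. In this way we choose successively trigonometric polynomials $f_j$ and finite sets $\mathcal T_j\subset(0,j^{-2}]$ such that
\[
\|f_j\|_{H^s}\leq2^{-j}\Big(1+\sum_{i<j}|\mathcal T_i|\Big)^{-1},\qquad
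\min_x\max_{t\in\mathcal T_j}|T_t^Pf_j(x)|\geq j+\sum_{i<j}\|\hat f_i\|_{\ell^1}.
\]
Then $f=\sum_jf_j$ belongs to $H^s$. The function $\max_{t\in\mathcal T_j}|T_t^P\sum_{i>j}f_i|$ has $L^2$ norm at most $2^{-j}$, so it tends to $0$ almost everywhere. Hence $\max_{t\in\mathcal T_j}|T_t^Pf(x)|\geq j-o(1)$ for a.e. $x$. Listing the elements of $\mathcal T_1,\mathcal T_2,\dots$ in order proves (ii). \qed

\end{document}
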